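# Weighted (2k−1)-Spanners with O(n^{1+1/k}) Edges in Near-Linear Time and Polylogarithmic Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted graph on $n$ vertices has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. Known algorithms that reach this bound for all $k$ have at least quadratic running time, and the fast algorithms lose in size or in stretch. We give a deterministic algorithm that reaches the bound in $O(m\log^{3/2}n)$ time. We also implement it deterministically in $\operatorname{polylog} n$ rounds of the CONGEST model. This yields deterministic distributed spanners with $n+n/t$ edges and stretch $O(t\log n)$.

## 1. Introduction

A subgraph $H$ of a weighted undirected graph $G$ is an *$\alpha$-spanner* if $d_H(u,v)\le\alpha\, d_G(u,v)$ for all $u,v$. The greedy algorithm [ADD+93] gives a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, with an absolute hidden constant. Under Erdős's girth conjecture this size is optimal for every fixed $k$.

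For unweighted graphs the greedy bound can be reached in linear time [HZ96], and in $O(k)$ randomized CONGEST rounds [EN19, FGV21]. For weighted graphs the best previous results are as follows.

| Source | Stretch | Edges | Complexity |
|---|---|---|---|
| [ADD+93] | $2k-1$ | $O(n^{1+1/k})$ | $\tilde O(mn^{1+1/k})$ time |
| [RZ11] | $2k-1$ | $O(n^{1+1/k})$ | $O(kn^{2+1/k})$ time |
| [BS07, RTZ05] | $2k-1$ | $O(kn^{1+1/k})$ | $O(km)$ time |
| [LS22] | $(1+\varepsilon)(2k-1)$ | $O(n^{1+1/k}\varepsilon^{-1}\log\varepsilon^{-1})$ | $O_\varepsilon(m)$ time |
| [BS07] | $2k-1$ | $O(kn^{1+1/k})$ | $\operatorname{poly}(k)$ rounds, randomized |
| [BEG+22, GGH+23] | $2k-1$ | $O(kn^{1+1/k})$ | $\operatorname{polylog} n$ rounds |
| [BEG+22] | $O(t\,4^{\log^*n}\log n)$ | $n+n/t$ | $t\operatorname{polylog} n$ rounds |

The near-linear-time results give the greedy bound only when $k=O(1)$ or $k=\Omega(\log n)$. We obtain it for every $k$. All hidden constants below are independent of $k$.

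**Theorem 1.** For every weighted graph and every integer $k\ge1$, a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges can be computed deterministically in $O(m\log^{3/2}n)$ time.

**Theorem 2.** Such a spanner can be computed deterministically in $\operatorname{polylog} n$ CONGEST rounds, with $m\operatorname{polylog} n$ total local computation.

**Corollary 3.** For every $t\ge1$, an $O(t\log n)$-spanner of a weighted graph with at most $n+n/t$ edges can be computed deterministically in $t\operatorname{polylog} n$ CONGEST rounds.

To our knowledge, Theorems 1 and 2 were not known even for randomized algorithms. Theorem 2 is also new for unweighted graphs, where the best deterministic bound was $O(nk+n^{1+1/k}\log k)$ edges [BEG+22, GGH+23]. The stretch in Corollary 3 is optimal up to a constant for $t\le n^{1-\Omega(1)}$, as subdivided cubic graphs of logarithmic girth show. We have not optimized the constants, which are very large.

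### Ideas

Write $q\approx n^{1/k}$. The Baswana–Sen algorithm pays about $q$ edges per vertex at each of $k$ levels. Algorithms that bucket edges by weight pay about $q$ edges per vertex in each of many weight classes. We use three new ideas.

1. **Pay at the bottleneck level (Section 3).** Treat weights as times. If all weights are nearly equal, a vertex needs to pay at only two levels: the final level, and the earlier level that it completes latest.

2. **Shrink the window of weights (Section 5).** Process every weight class with a budget well below $q$. Where this fails, it finds a small set of nearby centers. For slightly heavier edges the paths to these centers leave some stretch unused, so those edges can be covered cheaply. This reduces the number of classes per vertex from $\Lambda$ to $O(\log\Lambda)$ at a cost of $O(q/\Lambda)$ edges per vertex. We iterate it.

3. **Derandomize exponential shifts with constant loss (Section 7.3).** Give each center many tokens, fix their shifts level by level, and subsample the tokens only at the end.

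The process in Section 3 is a variant of [BS07]. Like Parter's fault-tolerant algorithm [Par22], it keeps several clusters per vertex. We also adapt ball growing [HZ96], contraction of light edges [MPVX15, LS22, BEG+22], shift-based clustering [MPX13, EN19], and gradual pairwise-independent sampling [Lub93, GGH+23]. Theorem 1 needs only Sections 2–6.

## 2. Conventions and a sampling lemma

Logarithms are to base 2. The input graph has no isolated vertices, and its weights are positive and scaled to be at least 1. Auxiliary graphs may have parallel edges.

In the sequential model, arithmetic (including logarithms and floors) takes unit time. In CONGEST, identifiers and messages have $O(\log n)$ bits, weights are integers bounded by a known polynomial in $n$, and all vertices know $n$ and $k$.

An edge $e=uv$ is *covered* by $H$ if $d_H(u,v)\le(2k-1)w(e)$. It suffices to cover every edge. We may assume that $n$ exceeds a large constant and that $2\le k\le\lceil\log n\rceil$. For larger $k$, use the spanner for $k=\lceil\log n\rceil$. Put
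$$q=\max\{q_0,\lceil 2n^{1/k}\rceil\},\qquad \ell=\lceil2\log n\rceil,\qquad\lambda=\lceil\log n\rceil^4,$$
where $q_0$ is a large absolute integer constant. Then $q^k>n$ and $k\log q=O(\log n)$.

We will cover any graph on $\nu\le n$ vertices with $O(\nu q)$ edges. The case $\nu<n$ is needed in Section 7.

**Lemma 4 (sampling).** Let $A$ be a finite set with nonnegative costs $c$, and let $Q\ge1$ be an integer. Given at most $n^2$ sets $X\subseteq A$, each of size $100Q\ell$, one can find $Z\subseteq A$ such that $c(Z)\le c(A)/Q$ and $|Z\cap X|\ge\ell$ for every $X$. The algorithm is deterministic and takes time $O(|A|+\sum|X|)$.

*Proof.* If $c(A)=0$, take $Z=A$. Otherwise include each element independently with probability $1/(2Q)$. The quantity
$$Q\,c(Z)/c(A)+\sum_X2^{\ell-|X\cap Z|}$$
has expectation at most $\frac12+4^\ell e^{-25\ell}<1$. Any outcome with value below 1 works. Fix the elements one at a time by conditional expectations. The conditional expectation of each summand is a product over the elements of $X$, so it can be updated in constant time. ∎

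Costs are 1 unless stated otherwise.

## 3. Nearly equal weights

Let $F$ be a weighted graph on $N\le n$ nodes. Each node has a *label* from a set $S$ with $|S|\le n$. An *$r$-link* between $x$ and $y$ is a pair of walks, one from $x$ and one from $y$, that have at most $r$ edges in total and end at nodes with the same label. If all labels are distinct, a link is just a walk from $x$ to $y$.

### The token process

Fix integers $Q\ge2$ and $h\ge1$. Give each label $\ell$ *tokens*, and let $A_0$ be the set of all tokens. The process defines sets $A_0\supseteq\dots\supseteq A_h$ and times $t_i(x)\in[0,\infty]$. Whenever $t_i(x)<\infty$, it also defines a list $T_i(x)\subseteq A_i$ of $\ell$ tokens.

Initially $t_0(x)=0$, and $T_0(x)$ consists of the tokens of the label of $x$. Level $i=0,\dots,h-1$ has three steps.

1. An edge $xy$ *arrives* at $x$ at time $\max\{w(xy),t_i(y)\}$. Node $x$ scans its edges of finite arrival time in order of arrival. It *selects* $xy$ if $T_i(y)$ is disjoint from $T_i(y')$ for all edges $xy'$ already selected at this level. It stops after $100Q$ selections. Let $M_i(x)$ be the set of selected edges.

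2. If $|M_i(x)|=100Q$, let $t_{i+1}(x)$ be the arrival time of the last selected edge, and let $X_x=\bigcup_{xy\in M_i(x)}T_i(y)$. Otherwise let $t_{i+1}(x)=\infty$.

3. Apply Lemma 4 to the sets $X_x\subseteq A_i$ to get $A_{i+1}$, with $|A_{i+1}|\le|A_i|/Q$. If $t_{i+1}(x)<\infty$, let $T_{i+1}(x)$ consist of $\ell$ tokens of $X_x\cap A_{i+1}$. Add the selected edges that supplied these tokens to the *skeleton*.

The times $t_i(x)$ need not be monotone in $i$. A node with $t_i(x)=\infty$ still scans its edges at level $i$.

The skeleton has at most $Nh\ell$ edges. If $F$ has no isolated nodes, the process takes $O(h|E(F)|\log n)$ time.

**Lemma 5.**

(a) For every $a\in T_i(x)$, the skeleton contains a walk of $i$ edges, each of weight at most $t_i(x)$, from $x$ to a node with the label of $a$.

(b) Suppose $xy$ arrives at $x$ at level $i$ at a time $\alpha<t_{i+1}(x)$. Then the skeleton together with $M_i(x)$ contains a $(2i+1)$-link between $x$ and $y$ whose edges all have weight at most $\alpha$.

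*Proof.* Part (a) follows by induction, since an edge supplying a token of $T_{i+1}(x)$ arrives by time $t_{i+1}(x)$.

In (b), the edge $xy$ is scanned. If it is selected, it is itself a link. Otherwise $T_i(y)$ and $T_i(y')$ share a token, for some selected edge $xy'$ that arrived by time $\alpha$. Take $xy'$ and the two walks given by (a). ∎

Keeping every $M_i(x)$ would cost a factor $h$. The next lemma keeps one of these sets per node.

Fix $1\le g\le h$ and put $\tau(x)=\max_{1\le i\le g}t_i(x)$. The *bottleneck level* $i(x)$ is the least $i\ge0$ with $t_{i+1}(x)=\tau(x)$. Let $H_g$ consist of the skeleton and the sets $M_{i(x)}(x)$. It has $O(NQ+Nh\ell)$ edges.

**Lemma 6 (bottleneck level).** Every edge $xy$ with $w(xy)<\max\{\tau(x),\tau(y)\}$ has a $(2g-1)$-link in $H_g$.

*Proof.* Name the endpoints so that either $\tau(x)>\tau(y)$, or $\tau(x)=\tau(y)$ and $i(x)\le i(y)$. Put $i=i(x)\le g-1$.

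We claim that $t_i(y)<\tau(x)$. This is clear if $i=0$ or $\tau(y)<\tau(x)$. Otherwise $0\le i-1<i(y)$, so the minimality of $i(y)$ gives $t_i(y)<\tau(y)=\tau(x)$.

Also $w(xy)<\tau(x)$. Hence at level $i$ the edge arrives at $x$ strictly before $\tau(x)=t_{i+1}(x)$, and Lemma 5(b) applies. ∎

**Proposition 7.** Let $F$ have $N\le n$ vertices, none isolated. In time $O(k|E(F)|\log n)$ one can compute a $(2k-1)$-spanner of $F$ with

(a) $O(Nq+Nk\ell)$ edges, if all weights are within a factor $1+1/k$ of each other;

(b) $O(Nkq+Nk\ell)$ edges, for arbitrary weights.

*Proof.* Run the process with distinct labels, $Q=q$ and $h=k$. Since $|A_k|\le N\ell/q^k<\ell$, we have $t_k(x)=\infty$ for all $x$.

(a) Take $g=k-1$, and output $H_{k-1}$ together with all sets $M_{k-1}(x)$. Consider an edge $xy$ of weight $w$. If $w<\max\{\tau(x),\tau(y)\}$, Lemma 6 gives a path of length at most
$$(2k-3)(1+1/k)w\le(2k-1)w.$$
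Otherwise $t_{k-1}(y)\le w$, so at level $k-1$ the edge arrives at $x$ at time $w<t_k(x)$. By Lemma 5(b) it is covered.

(b) Output the skeleton and all sets $M_i(x)$. For an edge $xy$ of weight $w$, take the least $i$ for which an endpoint, say $x$, has $t_{i+1}(x)>w$. Then $t_i(y)\le w$, and Lemma 5(b) applies with $\alpha=w$. ∎

## 4. Partial spanners on a budget

**Lemma 8.** Let $F$ be an unweighted graph on $N\le n$ nodes, none isolated, with labels from a set $S$ of size at most $n$. Let $Q\ge2$ and $1\le h\le\lceil\log n\rceil$ be integers. In time $O(|E(F)|\log n)$ one can find a subgraph with $O(NQ)$ edges and a set $S'\subseteq S$ with
$$|S'|\le\lambda|S|/Q^h$$
such that the following holds. Call a node *near* if it is within $h+2$ hops, in $F$, of a node with a label in $S'$. Then every edge either has two near endpoints or has a $(2h-1)$-link in the subgraph.

In particular, if $Q^h>\lambda|S|$, then every edge has such a link.

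*Proof.* Repeat the following until no node remains. Let $N'$ be the number of remaining nodes. Choose a most frequent label among them, and let $B_0$ be its remaining nodes, so $|B_0|\ge N'/|S|$. Let $B_i$ be the ball of radius $i$ around $B_0$ in the remaining graph.

If $|B_{i+1}|\le Q|B_i|$ for some $i<h$, take the first such $i$. Output a breadth-first forest of $B_{i+1}$ rooted at $B_0$, and delete $B_i$. This costs at most $Q$ edges per deleted node. Every deleted edge has a $(2i+1)$-link.

Otherwise put the label in $S'$ and delete $B_h$. Every deleted edge then has two near endpoints. Here $|B_h|>\delta N'$, where $\delta=Q^h/|S|$. So this case requires $\delta<1$, and it occurs at most $1+\delta^{-1}\ln N\le\lambda/\delta$ times.

Each search scans only edges that are then deleted. A heap maintains the label frequencies. ∎

## 5. Reducing the number of weight classes

In this section $k\ge100$. Define
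$$\varepsilon=\frac1{\min\{k,\log q\}}\le\frac1{100},\qquad h=\left\lfloor\frac{k-1/2}{(1+\varepsilon)^2}\right\rfloor .$$
Then
$$\varepsilon k\ge1,\qquad\varepsilon\log q\ge1,\qquad h\ge(1-4\varepsilon)k\ge k/2,\qquad\varepsilon k\log q\ge2\log\lambda.\tag{1}$$
The last inequality holds because $\varepsilon k\log q=\max\{k,\log q\}\ge\sqrt{\log n}$.

Put $w_j=(1+\varepsilon)^j$ and $\sigma_j=(1+\varepsilon)w_j$. *Class $j$* consists of the edges with weight in $(w_{j-1},w_j]$. By the choice of $h$,
$$\text{an edge $uv$ of class $j$ is covered if }d_H(u,v)\le2h\sigma_j.\tag{2}$$

We only ever add edges to the output $H$. A *layout* consists of an edge set $R$ and a vertex partition $P_j$ for each class $j$, such that:

- all edges outside $R$ are covered;
- each part of $P_j$ is spanned by a rooted tree in $H$ of weighted diameter at most $\varepsilon w_j$;
- no class-$j$ edge of $R$ lies inside a part of $P_j$.

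Let $F_j$ be the unweighted graph whose edges are the class-$j$ edges of $R$ and whose nodes are the parts of $P_j$ they touch. The *load* of the layout is $\nu^{-1}\sum_j|V(F_j)|$.

Suppose two nodes of $F_j$ are joined by a walk of $r$ edges of $F_j$ that belong to $H$. Crossing each part along its tree gives
$$d_H(u,v)\le(r+1)\sigma_j\quad\text{for all vertices $u,v$ of the two end parts.}\tag{3}$$

### 5.1 An initial layout

The first step is the contraction idea of [MPVX15, LS22]. We stop large parts from initiating merges, which is what the distributed implementation will need.

**Lemma 9.** By adding a forest to $H$, one obtains a layout of load $O(\varepsilon^{-2})$. This takes $O(m\log n)$ time.

*Proof.* Let $J$ be any upper bound on the number of nonempty classes. A part is *large* if it has at least $J$ vertices, and *small* otherwise. Let $\mathcal C_s$ be the partition into singletons for $s\le0$. For $s\ge0$, obtain $\mathcal C_{s+1}$ from $\mathcal C_s$ as follows.

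Each small part with an outgoing edge of weight at most $7^s$ picks one such edge. Among the picked edges that join two small parts, take a maximal matching of the parts, and merge the matched pairs. Each unmatched part that picked an edge attaches along that edge. By maximality, its target is large or matched. Add all edges used for merging to $H$.

A path in a new tree meets at most four old parts and three new edges. By induction, the trees of $\mathcal C_s$ have weighted diameter at most $7^s$.

For class $j$, take $P_j=\mathcal C_s$ with $s=\lfloor\log_7(\varepsilon w_j)\rfloor$. Class-$j$ edges inside a part of $P_j$ are covered, by (2). Let $R$ consist of all other edges.

Put $b=1+\lceil\log_7(1/\varepsilon)\rceil$, so that $7^{s+b}>w_j\ge1$. A small node of $F_j$ is not a part of $\mathcal C_{s+b+1}$: if it survives until step $s+b$, it picks an edge and is merged. Hence $F_j$ has at most
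$$2\bigl(|\mathcal C_s|-|\mathcal C_{s+b+1}|\bigr)$$
small nodes. These quantities sum over $s$ to at most $2(b+1)\nu$, and each $s$ serves $O(1/\varepsilon)$ classes. Large parts contribute at most $J\cdot\nu/J=\nu$ nodes over all classes. The load is therefore $O(b/\varepsilon)=O(\varepsilon^{-2})$.

For the time bound, take $J>\max\{m,\nu\}$, so that all parts are small. Pick only edges of a fixed minimum spanning forest, as the cut property allows. At step $s$, list its edges of weight at most $7^s$ that join different parts. They form a forest on the parts, and every part they touch is merged. So the number of parts drops by at least half the length of the list, and the lists have total length $O(\nu)$. Sweep through the sorted weights with a union–find structure, skip steps with empty lists, and read off the graphs $F_j$ during the sweep. ∎

### 5.2 Shrinking the load

**Lemma 10 (window lemma).** Suppose a layout has load at most $\Lambda$, where $2\le\Lambda\le q^{1/100}$. By adding $O(\nu q/\Lambda)$ edges to $H$, one obtains a layout of load at most $90\log\Lambda$ in which all parts are singletons. This takes $O(m\log n)$ time.

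*Proof.* Put $Q=\lceil q/\Lambda^2\rceil\ge\sqrt q$.

**First pass.** Label each node of each $F_j$ by the root of its tree. Apply Lemma 8 with parameters $Q,h$, obtaining a set $S_j$ of labels. Add the resulting subgraph to $H$. Also add a breadth-first forest of $F_j$ of depth $h+2$, rooted at the nodes with labels in $S_j$. The set $S=\bigcup_jS_j$ consists of vertices, and
$$|S|\le\lambda\Lambda n/Q^h.$$

Call an edge of $F_j$ *open* if both its end nodes are near. Labels within $F_j$ are distinct, so all other edges are covered, by (3) and (2).

For a vertex $v$ incident with an open edge, let $j(v)$ be the least class of such an edge. The breadth-first forest of that class gives a vertex $z(v)\in S$ with
$$d_H(v,z(v))\le(h+3)\sigma_{j(v)}.\tag{4}$$

**Parameters for the second pass.** By (1) and $n\le q^k$,
$$\log\frac{\lambda^2\Lambda n}{Q^h}\le2\log\lambda+(k-h)\log q+(2h+1)\log\Lambda\le5\varepsilon k\log q+3k\log\Lambda .$$
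Set
$$h'=1+\left\lfloor10\varepsilon k+\frac{6k\log\Lambda}{\log q}\right\rfloor,\qquad\eta=\frac{h'+5}{h},\qquad D=\left\lceil\frac{2\eta}{\varepsilon}\right\rceil.$$
Since $\log Q\ge\frac12\log q$, we have $Q^{h'}>\lambda|S|$. By (1),
$$\eta\le32\varepsilon+\frac{12\log\Lambda}{\log q}<\frac12,\qquad D\le65+24\log\Lambda\le90\log\Lambda.$$
In particular $h'<h$. Moreover,
$$(1+\varepsilon)^{-D}\le\frac1{1+2\eta}\le1-\eta.\tag{5}$$

**Second pass.** Call an open edge of class $j$ *late* if at least one endpoint $v$ has $j\ge j(v)+D$. Let $F'_j$ be the subgraph of $F_j$ formed by the late edges.

Each node $X$ of $F'_j$ chooses an incident late edge and an endpoint $v$ of it with $j(v)\le j-D$. The vertex $v$ need not lie in $X$. Add this edge to $H$, and give $X$ the label $z(v)$. By (4) and (5), the distance in $H$ from any vertex of $X$ to this label is at most
$$\sigma_j+(h+3)(1-\eta)\sigma_j\le(h-h'-1)\sigma_j.\tag{6}$$

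Apply Lemma 8 to $F'_j$ with these labels and parameters $Q,h'$, and add the result to $H$. Since $Q^{h'}>\lambda|S|$, every late edge $uv$ has a $(2h'-1)$-link. Apply (3) to its two walks, and join their ends through the common label using (6). This gives
$$d_H(u,v)\le(2h'+1)\sigma_j+2(h-h'-1)\sigma_j<2h\sigma_j .$$
By (2), every late edge is covered.

**The new layout.** Let the new set $R$ consist of the open edges that are not late, and use singleton partitions. A class-$j$ edge of $R$ satisfies $j(v)\le j<j(v)+D$ at *both* endpoints $v$. Thus each vertex meets at most $D$ classes, and the load is at most $D$.

The two passes add $O(Q\Lambda\nu)=O(\nu q/\Lambda)$ edges. Each edge takes part in at most two calls of Lemma 8, which gives the time bound. ∎

## 6. Proof of Theorem 1

If $k<100$, then $q\ge n^{1/100}\ge\ell$, and Proposition 7(b) suffices. Assume $k\ge100$.

Lemma 9 gives a layout of load $O(\log^2q)$. For large enough $q_0$, this is at most $\Lambda_0=q^{1/100}$, and $\Lambda_0>4096$. Apply Lemma 10 repeatedly, with $\Lambda_{i+1}=90\log\Lambda_i$, until the bound on the load is at most 4096.

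While $\Lambda_i>4096$ we have $\Lambda_{i+1}\le\Lambda_i/2$. The number of edges added is therefore
$$O\Bigl(\nu q\sum_i1/\Lambda_i\Bigr)=O(\nu q).$$
There are $O(\log^*n)$ iterations. Stretch does not accumulate between them, because each edge is covered by a path in $H$ itself.

Now all parts are singletons and $\sum_j|V(F_j)|=O(\nu)$. It remains to cover each $F_j$ with $O(q|V(F_j)|)$ edges.

**Case $k\ge\log q$.** Here $\varepsilon\log q=1$. Apply Lemma 8 to $F_j$ with distinct labels, parameter $h$, and $Q=2^{11}q$. By (1), $\log\lambda\le k/2$ and
$$h\log Q\ge k\log q-4k+11k/2>\log n+\log\lambda.$$
So every edge has a path of at most $2h-1$ edges of its own class, and is covered by (2).

**Case $k<\log q$.** Here $\varepsilon=1/k$, so Proposition 7(a) applies to $F_j$ with its original weights. Since $\log q\ge\sqrt{\log n}$, we have $k\ell=O(q)$, which gives the required size. Also $k^2<k\log q=O(\log n)$. This step therefore takes $O(km\log n)=O(m\log^{3/2}n)$ time.

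All other steps take $O(m\log n\log^*n)$ time. The output has $O(\nu q)$ edges, which is $O(n^{1+1/k})$ for $\nu=n$. ∎

## 7. The distributed algorithm

### 7.1 Making global sums available

We use the following result of Rozhoň and Ghaffari [RG20], in the form recorded in [BEG+22, Appendix F.3].

> In $\operatorname{polylog} n$ deterministic CONGEST rounds, with near-linear computation, one can find disjoint vertex sets (clusters) that contain at least half the vertices and are pairwise at hop distance at least 3. Each cluster is contained in a rooted tree of depth $\operatorname{polylog} n$ in the graph, and each vertex lies in $\operatorname{polylog} n$ of these trees.

For each cluster, form a *piece* from the edges with an endpoint in that cluster. These pieces are vertex-disjoint. Delete the clustered vertices and repeat on the remaining induced graph.

After $O(\log n)$ phases the pieces partition the edges, and their vertex counts sum to at most $2n$. So it suffices to cover each $\nu$-vertex piece with $O(\nu q)$ edges. We process the pieces of one phase simultaneously.

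Extend each cluster's tree by one edge to each vertex of its piece that is not yet in the tree. A piece can then sum and broadcast $\operatorname{polylog} n$-bit numbers in $\operatorname{polylog} n$ rounds. From now on we work inside one piece.

Labels are always vertices that know they are labels. A token is named by its label and an index, using $O(\log n)$ bits.

### 7.2 Distributed sampling

The first lemma is Luby's method [Lub93]. The second follows the gradual sampling idea of [GGH+23].

**Lemma 11.** Let $p=2^{-b}$ with $b=O(\log n)$. Let $\Phi(Z)$ be a sum of polynomially many terms $\phi_X(|X\cap Z|)$. Each term, including its token set $X$, is known to some vertex. Each $\phi_X$ is a polynomial of degree at most 2 with dyadic coefficients of $\operatorname{polylog} n$ bits.

In $\operatorname{polylog} n$ rounds one can find $Z$ such that $\Phi(Z)$ is at most its expectation under independent sampling with probability $p$. Every vertex can then test any token for membership in $Z$. The local computation is near-linear in the sizes of the sets held.

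*Proof.* Let $\hat a$ be the name of token $a$ followed by a 1, viewed as a vector over $\mathbb F_2$. For a uniform binary matrix $M$ with $b$ rows, put $Z=\{a:M\hat a=0\}$. The events $a\in Z$ have probability $p$ and are pairwise independent. So $\Phi$ has the same expectation as under independent sampling.

Fix the $O(\log^2n)$ bits of $M$ one at a time, row by row, by conditional expectations. Each bit needs two exact global sums and a broadcast.

To evaluate a term, discard the tokens excluded by completed rows. Each remaining token passes the current, unfinished row with probability $1/2$. Two tokens both pass with probability $1/4$ if their vectors differ in the unfixed positions. Otherwise this probability is $1/2$ or $0$, according to whether their partial inner products agree. Each later row contributes a factor $1/2$ for a token and $1/4$ for a pair. Sorting $X$ by the unfixed positions therefore gives the first two conditional moments of $|X\cap Z|$. ∎

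**Lemma 12.** For $Q\le n^{O(1)}$, the conclusion of Lemma 4 can be achieved in $\operatorname{polylog} n$ rounds with near-linear computation. Here each set $X$ is known to some vertex, and the costs are sums of dyadic contributions of $\operatorname{polylog} n$ bits known to vertices. Every vertex can test tokens of $A$ for membership in $Z$.

*Proof.* Assume $c(A)>0$. Let $p$ be the largest power of two with $p\le1/(6Q\ell)$. Start with $Z=\emptyset$.

Call $X$ *active* if $|X\cap Z|<\ell$, and give it weight $\omega_X=2^{\ell-|X\cap Z|}$. Let $\Psi$ be the total active weight. Initially $\Psi\le4^\ell$.

While $\Psi>0$, choose for each active $X$ a subset $X'\subseteq X\setminus Z$ of size $8/p<96Q\ell$. For a sample $Y\subseteq A$ of rate $p$, the quantity
$$\frac{c(Y)}{2p\,c(A)}+\frac4\Psi\sum_{X\text{ active}}\omega_X\left(1-\frac{|X'\cap Y|}8\right)^2$$
has expectation at most $\frac12+\frac12$. After clearing denominators, Lemma 11 finds $Y$ for which it is at most 1. Add $Y$ to $Z$.

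We have $c(Y)\le2p\,c(A)$. The active sets with $X'\cap Y=\emptyset$ have total weight at most $\Psi/4$, and every other active weight at least halves. So the new value of $\Psi$ is at most $5/8$ of the old one.

Since $(5/8)^3<1/4$, no set is active after $3\ell$ iterations. Finally, $c(Z)\le6\ell p\,c(A)\le c(A)/Q$. ∎

At each level of the token process, neighbors exchange only $t_i$ and $T_i$, which take $O(\log^2n)$ bits. By Lemma 12, **Proposition 7 holds in $\operatorname{polylog} n$ rounds.**

The same is true of **Lemma 8 when $Q\ge\log^2n$ and the nodes are single vertices.** Run the token process with unit weights, output $H_h$, and let $S'$ be the set of labels of tokens in $A_h$. The size is $O(NQ+Nh\ell)=O(NQ)$, and $|S'|\le\ell|S|/Q^h$. If an endpoint of an edge has $t_h=\infty$, Lemma 6 gives the link. Otherwise both endpoints are near, by Lemma 5(a).

### 7.3 Partial spanners for small budgets

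For small $Q$ the skeleton is too large. We replace it by a single forest.

**Lemma 13.** The conclusion of Lemma 8 can be achieved deterministically in $\operatorname{poly}(Q,\log n)$ rounds. This holds even if the nodes of $F$ are disjoint vertex sets spanned by trees of hop depth $\operatorname{polylog} n$.

*Proof.* Let $L$ be the least power of two with $L\ge h\ell$. Let $\kappa=\lceil\log(100\ell)\rceil$ and $K=2^\kappa L$. Then $K=O(\log^3n)$, so $K\le\lambda$.

Give each label $K$ tokens, forming a set $A_0$. Let $\xi_a\in[0,1)$ be the name of token $a$ read as a binary fraction. Let $d(a,x)$ be the hop distance in $F$ from $x$ to the nearest node with the label of $a$. Define
$$\operatorname{val}_i(a,x)=i+\xi_a-d(a,x).$$
Finite values of different tokens are never equal.

**Step 1: choose the shifts.** For $i=0,\dots,h-1$, do the following. Each node $x$ orders the tokens $a\in A_i$ with $\operatorname{val}_i(a,x)\ge-1$ by decreasing value. It cuts this order into consecutive blocks of size $100Q\ell$. It submits the first $2K+1$ complete blocks, or all complete blocks if there are fewer. Lemma 12 gives $A_{i+1}\subseteq A_i$ with $|A_{i+1}|\le|A_i|/Q$ that contains at least $\ell$ tokens of each submitted block.

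Let $S'$ be the set of labels of tokens in $A_h$. Then $|S'|\le\lambda|S|/Q^h$. Put
$$r_a=\max\{i:a\in A_i\},\qquad \operatorname{val}(a,x)=\operatorname{val}_{r_a}(a,x).$$
Let $\theta_t(x)$ be the $t$-th largest of the values $\operatorname{val}(\cdot,x)$. The tokens of the label of $x$ show that $\theta_K(x)\ge0$.

Call $x$ *far* if it is at least $h+2$ hops from every node with a label in $S'$. At a far node, all tokens of $A_h$ have value below $-1$. If an edge has an endpoint that is not far, then both its endpoints are near. So we need links only for edges between far nodes.

**Claim.** If $x$ is far and $L\le t\le K$, then at most $400Qt$ tokens have $\operatorname{val}(a,x)\ge\theta_t(x)-1$.

To prove the claim, write $\theta=\theta_t(x)\ge0$. Exactly $t$ tokens have final value at least $\theta$. For $i<h$ define
$$I_i=\{a\in A_i:\theta-1\le\operatorname{val}_i(a,x)<\theta\}.$$
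These sets are pairwise disjoint. A token with final value in $[\theta-1,\theta)$ has $r_a<h$ and belongs to $I_{r_a}$.

The set $I_i$ is an interval in the order used by $x$ at level $i$. Every token preceding it has final value at least $\theta$, so at most $t$ tokens precede it. Each submitted block inside $I_i$ contains $\ell$ tokens of $A_{i+1}$, and these also have final value at least $\theta$.

If $I_i$ contained $t+1$ complete blocks, the first $t+1$ of them would all be submitted. This would give more than $t$ tokens of final value at least $\theta$. Hence $I_i$ contains at most $t$ complete blocks, and all of them are submitted.

By disjointness, the sets $I_i$ together contain at most $t/\ell$ complete blocks. Each also meets at most two other blocks. The number of tokens in the claim is therefore at most
$$t+100Q\ell\,(t/\ell+2h)\le400Qt,$$
using $h\ell\le L\le t$. This proves the claim.

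**Step 2: subsample the tokens.** For $0\le j\le\kappa$, let $W_j(x)$ consist of the $2^jL$ tokens of largest value at $x$. For far $x$, put
$$U_j(x)=\{a:\operatorname{val}(a,x)\ge\theta_{2^jL}(x)-1\}.$$
By the claim, $|U_j(x)|\le400Q2^jL$. Define costs
$$c(a)=\sum_{x\text{ far}}\sum_{j}4^{-j}\,\mathbf 1[a\in U_j(x)],$$
so that $c(A_0)=O(NQL)$.

Apply Lemma 12 with these costs and with $L$ in place of $Q$. Every node $x$ submits $100L\ell$ tokens of $W_\kappa(x)$. We obtain a set $Z_0$ that meets every $W_\kappa(x)$ and has $c(Z_0)=O(NQ)$.

Now consider three independent samples $Z_1,Z_2,Z_3$ of $A_0$, each of rate $1/L$. For $s\in\{1,2,3\}$, put $\mu_s(x,0)=1$ and
$$\mu_s(x,j)=\left(1-\frac{|W_{j-1}(x)\cap Z_s|}{2^{j-1}}\right)^2\qquad(j\ge1).$$
A variance calculation gives $\mathbb E\,\mu_s(x,j)\le2^{1-j}$. Define
$$\Phi=\sum_{x\text{ far}}\ \sum_{j=0}^\kappa\ \sum_{s=0}^3|U_j(x)\cap Z_s|\prod_{s'\in\{1,2,3\}\setminus\{s\}}\mu_{s'}(x,j).$$

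The terms with $s=0$ have total expectation at most $8c(Z_0)$. Each term with $s\ge1$ has expectation at most $400Q2^j\cdot4^{1-j}$. Thus $\mathbb E\,\Phi=O(NQ)$.

Fix $Z_1,Z_2,Z_3$ in turn. With the earlier samples fixed and the later ones averaged out, $\Phi$ has the form required by Lemma 11. So we obtain samples with $\Phi=O(NQ)$. Let $Z=Z_0\cup Z_1\cup Z_2\cup Z_3$.

The *winner* $a(x)$ is the token of $Z$ of largest value at $x$. Call its value $f(x)$. Since $Z$ meets $W_\kappa(x)$, we have $a(x)\in W_\kappa(x)$ and $f(x)\ge0$.

Let $j_x$ be the least $j$ with $a(x)\in W_j(x)$. Then $\mu_s(x,j_x)=1$ for $s=1,2,3$. All terms of $\Phi$ are nonnegative, so
$$\sum_{x\text{ far}}|U_{j_x}(x)\cap Z|\le\Phi=O(NQ).\tag{7}$$

**Step 3: output the edges.** We use the following consistency property.

> (∗) Let $y$ be the next node on a shortest path from $x$ to the label of $a$. Every token that beats $a$ at $y$ also beats $a$ at $x$.

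Indeed, from $y$ to $x$ the value of $a$ drops by exactly 1, and every other value drops by at most 1.

Each node $x$ with $d(a(x),x)>0$ outputs one edge to a neighbor closer to the label of $a(x)$. By (∗), this neighbor has the same winner. These edges form a forest, in which $x$ reaches a node with the label of $a(x)$ in $d(a(x),x)$ hops. Since $f(x)\ge0$, this is at most $r_{a(x)}$ hops.

Next, each far node $x$ considers its neighbors $y$ with $f(y)\ge f(x)$. For each distinct winner among them, it outputs one edge to such a neighbor with that winner. Each of these winners has value at least $f(x)-1$ at $x$, so it lies in $U_{j_x}(x)\cap Z$. By (7), the output has $O(NQ)$ edges.

Let $xy$ be an edge between far nodes with $f(y)\ge f(x)$, and put $a=a(y)$. Since $y$ is far and $f(y)\ge0$, we have $r_a\le h-1$. Node $x$ outputs an edge $xy'$ with $a(y')=a$. This edge and the forest paths from $y'$ and $y$ form a $(2h-1)$-link.

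**Implementation.** At each level, and for the final values, a node needs only its $P$ best tokens among those of value at least $-1$, where $P=O(QK\ell)$. Their labels are within $h+1$ hops.

Run $h+1$ Bellman–Ford iterations in which each node retains its $P$ best tokens. Tentative values never exceed true values. By (∗), a token among the best $P$ at $x$ is among the best $P$ at every node of a shortest path to its label. Hence it reaches $x$ with its true value.

When a node is a vertex set, its lists are merged and truncated along its tree. Choosing one edge for each of at most $P$ tokens is also an aggregation along the tree. The root holds the node's terms in Lemmas 11 and 12. All of this takes $\operatorname{poly}(Q,\log n)$ rounds, and that much computation per edge. ∎

### 7.4 Proof of Theorem 2

If $k<100$, use the distributed version of Proposition 7(b). Otherwise follow Section 6 in each piece.

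There are $O(\varepsilon^{-1}\log n)$ weight classes. Let $J=\Theta(\log^2n)$, with $J\ge\log^2 n$, be an upper bound on their number. In each pass we process the classes one after another.

**Case $q\ge J^{100}$.** The layout with singleton parts already has load at most $J\le q^{1/100}$, so we skip Lemma 9. Every call of Lemma 8 has single vertices as nodes and $Q\ge\sqrt q\ge\log^2n$. Section 7.2 implements these calls, as well as Proposition 7.

**Case $q<J^{100}$.** Now $q\le\operatorname{polylog} n$ and $k\ge\log q$. Run Lemma 9 with this value of $J$. It has $O(\log n)$ steps.

A part formed around a matched pair has hop diameter at most $4J$. The hop diameter of a large part grows by at most $2J$ per step. So all trees have hop diameter $O(J\log n)$.

The picked edges form a graph of out-degree at most one on the parts. It can be 3-colored in $O(\log^*n)$ simulated rounds [CV86], as in [BEG+22, Section 4]. To find the maximal matching, go through the three colors. Unmatched small parts of the current color propose to their targets, and each unmatched small target accepts one proposal.

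Thus Lemma 9 takes $\operatorname{polylog} n$ rounds. Every call of Lemma 8 has $Q=O(q)$, so Lemma 13 implements it in $\operatorname{polylog} n$ rounds.

In both cases, the remaining operations of Lemma 10 are breadth-first searches of depth $h+2$, the exchange of $j(v)$ and $z(v)$ between neighbors, and the choice of one incident edge per node. Each takes $\operatorname{polylog} n$ rounds.

The sets $X_x$ in the token process have size at most $\ell\deg(x)$, and all lists in the second case have polylogarithmic size. So the total computation is $m\operatorname{polylog} n$. Summing the output sizes over the pieces gives $O(nq)=O(n^{1+1/k})$ edges. ∎

### 7.5 Proof of Corollary 3

An *$r$-cluster graph* is obtained from the network by contracting disjoint rooted trees of hop radius at most $r$. We use the following case of [BEG+22, Theorem 1.2].

> Suppose a deterministic algorithm computes an $\alpha$-spanner with $O(N)$ edges of any weighted $N$-node $r$-cluster graph in $r\operatorname{polylog} n$ rounds. Then, for every $t\ge1$, an $O(t\alpha)$-spanner of the network with $n+n/t$ edges can be computed deterministically in $t\operatorname{polylog} n$ rounds.

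Run our algorithm with $k=\lceil\log n\rceil$, so that $q=q_0$. On an $N$-node graph it gives $O(N)$ edges and stretch $O(\log n)$. Only the second case of Section 7.4 occurs.

In that case a node stores $\operatorname{polylog} n$ bits, apart from information about individual edges, which can stay at their physical endpoints. A node communicates by announcing its state and marking $\operatorname{polylog} n$ incident edges. From incoming messages it needs only minima, best-$P$ lists, or sums over its children in a tree. On an $r$-cluster graph, each such operation takes $r\operatorname{polylog} n$ rounds by broadcast and convergecast.

The clustering of Section 7.1 also runs on cluster graphs with an $O(r)$ overhead [BEG+22, Appendix F.3]. The quoted theorem therefore applies with $\alpha=O(\log n)$. ∎
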